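# An Efficient Approximation Scheme for Guillotine Knapsack via L-packings

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the two-dimensional guillotine knapsack problem, a most profitable subset of $n$ given rectangles has to be cut out of an $N\times N$ square by edge-to-edge cuts. The best approximation factor known in polynomial time is $3+\varepsilon$ [Jansen and Zhang, SODA 2004]. A factor $1+\varepsilon$ is known in pseudo-polynomial time $(nN)^{O_\varepsilon(1)}$ [Khan, Maiti, Sharma and Wiese, SoCG 2021]. We obtain the factor $1+\varepsilon$ in time $f(\varepsilon)$ times a *fixed* polynomial in the binary input length, for arbitrary profits, with and without rotations. Under the $k$-SUM conjecture, no such algorithm exists when the guillotine constraint is dropped [Kar, Khan and Wiese, 2026].

Our starting point is the L-packing technique of Gálvez et al. [FOCS 2017]. We give a version of it whose exponent does not depend on $\varepsilon$. We then show that several L-packings competing for the same items can be decoupled almost completely.

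## 1 Introduction

An instance of *guillotine knapsack* consists of an $N\times N$ square and $n$ rectangular items. Item $i$ has width $w(i)\le N$, height $h(i)\le N$ and profit $p(i)$, all positive integers written in binary. A *guillotine cut* divides a rectangle in two along a horizontal or vertical line. A *guillotine packing* is an axis-parallel, non-overlapping placement of some of the items in the square, such that repeated guillotine cuts separate them without crossing any of them. We seek such a packing of maximum profit $opt$. In the variant *with rotations*, items may be turned by 90 degrees.

Machines that cut glass, wood or sheet metal often make only guillotine cuts, and the problem has been studied in operations research for decades [5, 10]. To our knowledge, the best polynomial-time factor is still the $3+\varepsilon$ of Jansen and Zhang [13]. Abed et al. [1] gave a quasi-polynomial approximation scheme for unit profits and quasi-polynomially bounded $N$. Khan, Maiti, Sharma and Wiese [17] achieved $1+\varepsilon$ for arbitrary profits in time $(nN)^{O_\varepsilon(1)}$. Thus no scheme with an exponent independent of $\varepsilon$ was known, even for unit profits and polynomially bounded $N$.

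A near-optimal guillotine packing consists of constantly many boxes and L-shaped regions [17]. Gálvez et al. [8] introduced packings in such a region for knapsack *without* the guillotine constraint. Their idea is to delete a cheap set of items and shift the others to a small set of coordinates, on which dynamic programming is possible. This gives a PTAS for one L, with an exponent that grows quickly with $1/\varepsilon$. The known algorithm for several L's is pseudo-polynomial [9].

### 1.1 Our contribution

We give an efficient polynomial-time approximation scheme (EPTAS).

**Theorem 1.** *There is a deterministic $(1+\varepsilon)$-approximation algorithm for guillotine knapsack, with or without rotations, that runs in time $f(\varepsilon)\,|I|^{c}$. Here $|I|$ is the binary input length, $f$ is computable and $c$ is an absolute constant.*

The function $f$ is very large. Without rotations it cannot be a polynomial unless P = NP, since unit-profit items of equal height encode 3-Partition.

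Call the ratio of an item's area to its profit its *cost*. We observe that the items of small cost have total profit $O(opt)$ in the *whole input*. For these items an additive error suffices, and thresholds can be guessed among constantly many quantiles. The proof then has three parts.

1. *One L.* We follow the delete-and-shift idea of [8], but delete whole runs of items in the manner of Baker [3]. The dynamic program then needs only $O(n)$ coordinates in each direction (Section 2).
2. *Several L's.* If two L's compete for items of the same length, they trade: one takes the horizontal items and the other the vertical ones. An item may still be wanted by one L for its width and by another for its height. We break these conflicts into short chains, each with few enough options to enumerate (Section 3).
3. *Profitable items.* A few items have to be chosen exactly. We find them by combining colour coding [2] with Stockmeyer's algorithm for slicing floorplans [18] (Section 4).

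### 1.2 Other related work

Without the guillotine constraint, the factors $17/9+\varepsilon$ and, with rotations, $3/2+\varepsilon$ of [8] were recently improved by Kar, Khan and Wiese [14]. They also show that a $(1+\varepsilon)$-approximation for that problem needs time $n^{\Omega(1/\varepsilon)}$ under the $k$-SUM conjecture, even for unit profits. W[1]-hardness was shown earlier in [11]. Theorem 1 therefore separates the two problems, under either assumption. An EPTAS is known for packing squares [12]. For guillotine bin packing and strip packing, see [4, 16].

## 2 An Efficient Scheme for L-packings

Throughout, $\varepsilon$ is small and $1/\varepsilon$ is an integer.

To *peel* an item *horizontally* from a rectangle, we cut off a strip along the bottom that is as high as the item, and put the item in it. The item's width is then its *length* and its height is its *thickness*. Peeling *vertically* uses a strip along the left side, with the two roles exchanged. We also peel rectangles that contain several items.

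An *L-packing* is a sequence of items peeled one after another. Its horizontal and its vertical items form its two *arms*, and the rectangle that remains is its *hole*. The *level* of an arm is the total thickness of its items peeled so far.

Given a *corner* $(w,h)$, the *deadline* $D(i)$ of a horizontal item is $w$ minus its length. That of a vertical item is $h$ minus its length. A sequence is *valid* for the corner if each item is peeled while the level of the other arm is at most its deadline. A valid sequence fits in any rectangle of size at least $w\times h$ that has room for the final levels. Any change that increases no length and no level preserves validity.

**Theorem 2.** *Suppose we are given a corner and disjoint sets of horizontal and of vertical items, with integer profits summing to $\Pi$. A valid sequence whose profit is within $3\varepsilon\Pi$ of the maximum can be found in time $f(\varepsilon)(|I|+\Pi)^{O(1)}$.*

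*Proof.* Order each set by non-decreasing deadline. We may assume that both arms of an optimal sequence follow this order. Indeed, if two consecutive items of an arm are out of order, the first can be postponed until just after the second.

A *run* is a maximal group of consecutive items from one arm. Among the valid interleavings of the two sorted arms, take one with the fewest runs $R_1,\dots,R_t$. Let $f_r$ be the first item of $R_r$, and let $z_r$ be the level of its arm after $R_r$, with $z_0=0$. Then
$$z_{r-1}\le D(f_r)<z_{r+1}\qquad(r\le t-2).$$
The first inequality is validity. If the second failed, we could move $R_r$ behind $R_{r+1}$ and merge it with $R_{r+2}$.

*Deleting and shifting.* Let $K=2/\varepsilon$. For all $r\le t-3$ in one residue class modulo $K$, delete $R_{r+1}$ and $R_{r+2}$. For some class this loses at most $\varepsilon\Pi$. After each such $R_r$, raise the level of its own arm to $D(f_{r+1})$ and that of the other arm to $D(f_r)$. The new levels are below $z_{r+2}$ and $z_{r+1}$ respectively, so later items still meet their deadlines. The sequence now consists of *windows* of at most $K$ runs. Between windows, both levels are deadlines of input items.

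*The dynamic program.* A state consists of a position in each sorted list and two levels, each equal to $0$, $\infty$ or a deadline. There are $O(n^4)$ states. A transition uses only items between the old and the new positions. It starts at the old levels and must end at or below the new ones. We compute a most profitable path. It suffices to solve each transition with an error of at most $2\varepsilon\Pi'$ against solutions with at most $K$ runs, where $\Pi'$ is the profit of the items between the positions.

Cut the two sublists into $O(K/\varepsilon)$ consecutive blocks, each a single item or of profit at most $\varepsilon\Pi'/K$. At most $K$ blocks contain items of two different runs, and we give those blocks up. Guess the run to which each other block belongs. Guess also the profit of each run, rounded down to a multiple of $\varepsilon\Pi'/K$.

Build the runs in order. For each run, consider the items in its blocks whose deadline is at least the current level of the other arm. Choose a subset of minimum thickness that reaches the guessed profit, using the standard knapsack dynamic program. For the correct guesses, induction shows that our levels never exceed those of the given solution. The error is at most $2\varepsilon\Pi'$, and the number of guesses depends only on $\varepsilon$. ∎

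## 3 A Profitable Structured Packing

### 3.1 Layouts

We use two kinds of *boxes*.

- A *stack* holds items that are all peeled in the same direction. Their lengths lie in $(\lambda/2,\lambda]$, where $\lambda$ is at most the length of the box.
- An *area box* has size $(a+a')\times(b+b')$. It holds items of width at most $a$, height at most $b$ and total area at most $a'b'$.

Next-Fit-Decreasing-Height (NFDH) [6] packs an area box in shelves, and hence by guillotine cuts. Indeed, each shelf but the last is filled to a width above $a'$ by items at least as high as the next shelf. So the shelves after the first have total height at most $b'$.

A *layout* is a tree of rectangles. An inner node either is divided between two children by a guillotine cut, or is an *L-node*: it carries an L-packing whose hole holds its only child. Leaves are boxes, possibly empty. A child may be smaller than the room left for it. Every layout is a guillotine packing.

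An L-packing in a $w\times h$ rectangle is *thin* if its hole has size at least $\frac34w\times\frac34h$, its horizontal items are longer than $w/2$, and its vertical items are longer than $h/2$.

**Lemma 3.** *Any guillotine packing in a rectangle can be turned into a layout with $O_\varepsilon(1)$ nodes and thin L-packings, losing an $O(\varepsilon)$ fraction of its profit and rotating no item.*

This is a variant of the structural result of [17]. We prove it in this form in Appendix A.

### 3.2 Item classification

Scale the knapsack to the unit square. By trying $O(\log n)$ factors, scale the profits so that $1/2<opt\le1$. It now suffices to lose $O(\varepsilon)$ profit in total.

Round profits down to multiples of $\varepsilon/n$ and discard the items of profit zero. The *cost* of item $i$ is $w(i)h(i)/p(i)$. Items of cost above $1/\varepsilon$ contribute at most $\varepsilon$ to any packing, so we discard them too. An item is *dense* if its cost is below $1/8$, and *sparse* otherwise.

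**Lemma 4.** *The dense items of the input have total profit at most $2$.*

*Proof.* Otherwise some of them have total profit in $(2,3]$, and hence area at most $3/8$. Pack them by NFDH in a strip of width 1. The shelves after the first have total height at most twice the area [6]. The items therefore split into two guillotine packings, one of which has profit above 1. ∎

Group the dense items into *cost classes* $[2^j,2^{j+1})$, and rank the classes by decreasing total profit. Take a sufficiently fast-growing integer sequence $m_0<m_1<\cdots$ that depends only on $\varepsilon$. For some $r<1/\varepsilon$, the following two sets together have profit at most $3\varepsilon$:

- the items of a fixed optimal packing with profit in $(1/m_{r+1},1/m_r]$;
- the dense items in classes of rank in $(m_r,m_{r+1}]$.

Remove both sets from that packing, and put $m=m_r$ and $\pi=1/m_{r+1}$.

An item is *heavy* if its profit exceeds $1/m$, and *light* if its profit is at most $\pi$. A light item is *flat* if it is sparse or lies in one of the first $m$ classes. It is *steep* if it is dense and its class has rank above $m_{r+1}$.

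**Convention.** A *constant* may depend on $\varepsilon$ and $m$, but not on $\pi$. By the choice of the sequence, $\pi$ is as small as we wish compared with all constants. Several steps below lose $O(\delta+\pi)$ profit per application, and are applied a constant number of times that does not depend on $\delta$. In each such step, $\delta$ denotes a constant chosen so small that the total loss is $O(\varepsilon)$.

Each class of steep items has profit at most $2\pi$. Summing a geometric series gives, for all $s$ and $\lambda$:
$$\text{the steep input items of cost}\le s\text{ have total area}\le 8\pi s;\tag{1}$$
$$\text{those among them of length}>\lambda/2\text{ have total thickness}\le 16\pi s/\lambda.\tag{2}$$

To *prune* a set of steep items, delete them in order of decreasing cost until profit $\delta$ has been deleted or the set is empty. If anything remains, let $s$ be the last cost deleted. The deleted items have area at least $\delta s$, and the remaining ones have cost at most $s$. If the lengths lie in $(\lambda/2,\lambda]$, pruning frees thickness at least $\delta s/\lambda$. By (2), it then at least halves the thickness of the set.

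**Lemma 5.** *There is a layout of constant size and profit $opt-O(\varepsilon)$ in which each heavy item is alone in a leaf, all other items are light, and the L-packings are thin and contain only steep items.*

*Proof.* Apply Lemma 3. There are at most $m$ heavy items. Those in stacks or L-packings are isolated by splitting at them. In an area box, cut the NFDH packing above and below each shelf that contains a heavy item, and on both sides of each such item. Apply Lemma 3 again to the $O(m)$ rectangles of light items that remain.

The flat items occupy constantly many cost intervals $[c,2c)$. Fix one of them, and an arm with lengths in $(\lambda/2,\lambda]$. An item $i$ of this interval and arm has thickness between $cp(i)/\lambda$ and $4cp(i)/\lambda$.

Put $t=\delta c/\lambda$. Divide these items into $O(1/\delta)$ consecutive groups, each of thickness in $[t/2,t]$, except that the last may be thinner. Delete the first two groups, losing at most $2\delta$. Peel each other group as a stack at the time of its first item. This brings forward thickness at most $t$ at any moment, and the deletion pays for it. Finally, split the L-packings at the new stacks. ∎

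### 3.3 Separating the lengths

The *path* of an L-packing is the staircase traced by the size $(w,h)$ of the remaining rectangle. A vertical item moves it left and a horizontal item moves it down. When an item is deleted, we may keep its segment as an idle move or contract it. We can split an L-packing at any point of its path, deleting at most one item.

If the path goes from $(w_1,h_1)$ to $(w_2,h_2)$, the *range* of the horizontal arm is $(w_2,w_1]$ and that of the vertical arm is $(h_2,h_1]$. Two arms are *of the same kind* if they have the same direction or if rotations are allowed.

**Lemma 6.** *In Lemma 5 we may also assume that distinct arms of the same kind have disjoint ranges.*

*Proof.* We use two operations.

*Trading between two L-packings.* Let the horizontal arms of $A$ and $B$ have the same range, of length $X$. Suppose first that the path of $A$ starts no lower and ends no lower than that of $B$. Let $B$ descend from height $H$ to $H-Y$. Split $A$ at its first point $u$ of height $H$, or at its end if there is no such point. Prune these four sets:

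- the vertical items of $A$, and those of $B$, each of thickness at most $X$;
- the horizontal items of $B$, and those of $A$ after $u$, each of thickness at most $Y$.

The first two sets now have total thickness at most $X$, and the last two at most $Y$.

Replace $B$ by two horizontal stacks holding the last two sets. These items are short enough because $A$ and $B$ start at the same width. In $A$, keep the part before $u$ and contract its idle moves. Follow it by two vertical stacks holding the other vertical items of $A$ and those of $B$. These items are short enough because the height at $u$ is at least $H$. Both holes still fit, and only an initial part of $A$ remains an L-packing.

If neither path starts and ends no lower than the other, the paths meet. Split both at a common point. Each of the two resulting pairs shares an endpoint, so the previous case applies to it.

The operation works symmetrically for vertical arms. With rotations, it works for any two arms of different L-packings.

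*Trading within one L-packing.* This is needed only with rotations. Suppose that $w_1\ge h_1$, that $w_2\ge h_2$, and that the two ranges meet. Split at the first point $u$ of width $h_1$. The vertical items after $u$ have thickness at most $h_1-w_2\le h_1-h_2$. Prune them, and prune the horizontal arm. Contract the idle moves before $u$, and peel all items after $u$ horizontally, in two stacks. These fit, and the remaining L-packing has disjoint ranges.

Up to reflection, the only other case is a path whose endpoints lie on different sides of the diagonal $w=h$. Split it on the diagonal and treat both parts in this way.

*Order of the operations.* If rotations are allowed, first apply the second operation to every L-packing. Call the L-packings at this point *ancestors*. Then consider in turn each pair $\alpha,\beta$ of arms of the same kind in different ancestors. The current descendants of $\alpha$ have disjoint ranges, and so do those of $\beta$. Split them at all endpoints of these ranges, and trade within each pair of equal ranges.

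Ranges are only ever split or shrunk, so separated arms stay separated. Each round multiplies the number of L-packings by at most a constant. Hence the number of operations is constant and independent of $\delta$. ∎

### 3.4 Assigning items to arms

We now describe what the algorithm will guess. Sort the steep input items by width, by height and by cost. Cut each list into $O(1/\delta)$ blocks of profit at most $\delta$. A *cell* is an intersection of three blocks, one from each list. The *grid values* are $0$, the largest width in each width block, and the largest height in each height block.

A *labelling* assigns to each cell, and to each of the two sides (width and height), at most one arm in which that side may serve as the length. The items of the cell are then *available* to that arm, with that side as their length.

An item is *shared* if both its sides are labelled. Its *type* consists of its two labels and the intervals $[(1+\varepsilon/2)^j,(1+\varepsilon/2)^{j+1})$ that contain its width, height and profit. Two arms are *linked* if they are the two labels of a shared item. Links divide the L-nodes into connected *components*. Put $\kappa=(1+\varepsilon^{-2})^{1/\varepsilon^2}$.

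**Lemma 7.** *For a grid of constant size, there are a labelling and a layout of constant size and profit $opt-O(\varepsilon)$ with the following properties.*

*(a) Each heavy item is alone in a leaf. All other items in boxes are light and unlabelled.*

*(b) Each L-node has a corner made of grid values, and carries a valid sequence of available items. Every valid sequence of available items fits in the node and leaves room for its child.*

*(c) The shared items of each component have at most $\log_\kappa n+O(1)$ types. Those available to any one arm have thicknesses within a factor $4/3$ of each other.*

*Proof.* Start from Lemma 6 and contract all idle moves. Let $k$ be the number of L-packings. For an arm $\alpha$, let $(\lambda'_\alpha,\lambda_\alpha]$ be its range and $\bar\alpha$ the other arm of its L-packing. By thinness, $\lambda'_\alpha\ge\frac34\lambda_\alpha$. Also, the items of $\alpha$ are longer than $\lambda_\alpha/2$ and have total thickness at most $\lambda_{\bar\alpha}/4$.

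A side of an item *matches* $\alpha$ if it may serve as the length in $\alpha$ and lies in the range of $\alpha$. Each side matches at most one arm.

*Step 1: costs along an arm.* For an integer $u\ge0$, consider the items of $\alpha$ among the first $u$ items of its L-packing. Let $s_\alpha(u)$ be the largest $s$ such that those of cost at least $s$ have profit at least $\delta$, or $0$ if there is no such $s$. Interpolate linearly to real $u$. The function is non-decreasing, and we write $s_\alpha$ for its final value.

The *prefix at $u$* consists of the first $\lceil u\rceil$ items. In it, the items of $\alpha$ of cost above $s_\alpha(u)$ have profit at most $\delta+\pi$. Moreover,
$$\text{the level of }\alpha\text{ after the prefix is at least }\delta s_\alpha(u)/\lambda_\alpha.\tag{3}$$

*Step 2: partners.* Say that $\alpha$ *sees* $\beta$ if $\alpha$ contains an item of cost at most $s_\alpha$ whose thickness matches $\beta$. This thickness exceeds $\frac34\lambda_\beta$. So thinness and (2) give
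$$\lambda_\beta<\lambda_{\bar\alpha}\qquad\text{and}\qquad\lambda_\beta\le32\pi s_\alpha/\lambda_\alpha.\tag{4}$$

Two arms, possibly equal, are *partners* if each sees the other. The partners of an arm are of the same kind, so they are ordered by their ranges. For partners $\alpha,\beta$ define
$$I_{\alpha\beta}=(l,\ \min\{s_\alpha,s_\beta\}].$$
Here $l$ is the largest $s_\gamma$ over the partners $\gamma$ of $\beta$ above $\alpha$ and the partners $\gamma$ of $\alpha$ above $\beta$, and $l=0$ if there are none. For fixed $\alpha$, the intervals $I_{\alpha\beta}$ are pairwise disjoint.

*Step 3: breakpoints.* We choose *breakpoints* $u$ in each L-packing, beginning with its end. The *thresholds* of $\alpha$ are $0$ and the values $s_\alpha(u)$ at the breakpoints.

To *insert* a value $s\le s_\alpha$ in $\alpha$, add a breakpoint $u$ with $s_\alpha(u)=s$. If $s_{\bar\alpha}(u)$ lies in some $I_{\bar\alpha\beta}$, go on to insert that value in $\beta$. By (4) we have $\lambda_\beta<\lambda_\alpha$, so this process ends within $2k$ steps.

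Let $b$ be a constant, fixed below in terms of $k$ and $\varepsilon$. For each non-empty $I_{\alpha\beta}$, insert in both $\alpha$ and $\beta$ its two endpoints and those of the numbers
$$\tfrac12\lambda_\alpha\lambda_\beta\,(2n/\varepsilon)^{j/b},\qquad j=0,\dots,b,\tag{5}$$
that it contains. This creates $O(bk^3)$ breakpoints, regardless of $\delta$.

The arms $\alpha$ and $\beta$ now have the same thresholds in $I_{\alpha\beta}$. This follows from the insertion rule, because $s_\alpha$ or an endpoint of another interval $I_{\alpha\beta'}$ can lie in $I_{\alpha\beta}$ only as its upper endpoint.

Split the L-packings after the prefixes at the breakpoints. The resulting *pieces* will be our L-nodes. In the piece between consecutive breakpoints $u'<u$ (with $u'=0$ for the first piece), arm $\alpha$ gets the *cost interval* $(s_\alpha(u'),s_\alpha(u)]$.

*Step 4: absorbing items of lower cost.* Fix a breakpoint $u$ and one of its two arms $\alpha$, and put $s=s_\alpha(u)$. Delete the items of $\alpha$ in the prefix that have cost above $s$.

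Let $\lambda\ge\frac34\lambda_\alpha$ be the length that was left for $\alpha$ after the prefix. Let $E_{\alpha,u}$ be the set of steep input items of cost at most $s$ that can be peeled in the direction of $\alpha$ with length at most $\lambda$ and thickness at most $32\pi s/\lambda_\alpha$.

By (1), this whole set fits in two boxes of length $\lambda$ and total thickness $O(\pi s/\lambda_\alpha)$. One is a stack for the items longer than $\lambda/2$, and the other is an area box for the rest. Peel these boxes at the breakpoint, and move into them all items of $E_{\alpha,u}$ that are still in any L-packing. We check below that there is room.

After this is done for all $\alpha$ and $u$, every item left in a piece has its cost in the cost interval of its arm. Indeed, by (2), an item of lower cost was absorbed at the preceding breakpoint. Its length also matches $\alpha$, since a shorter item was absorbed at the last breakpoint.

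*Step 5: corners.* Suppose that a piece starts at the point $(w,h)$ of the original path. Let $q\le w$ and $q'\le h$ be the largest such grid values. Delete the horizontal items of the piece that are longer than $q$, and the vertical ones longer than $q'$. These lie in at most four blocks.

Move to a stack the longest initial segment of the vertical items that has thickness at most $w-q$, and delete the next vertical item. Do the same for the horizontal items, with $h-q'$. Peel these two stacks first. They leave a rectangle of size at least $q\times q'$.

The rest of the piece is valid for $(q,q')$. Indeed, a horizontal item either has no vertical item left before it, or has lost vertical thickness at least $w-q$ before it. Vertical items are symmetric.

*Step 6: items in boxes.* Prune the steep items of every box $Z$. If some remain, let $s$ be the last cost deleted. Let $E_Z$ be the set of steep input items of cost at most $s$ that satisfy the side restrictions of $Z$ in a permitted orientation. For a stack this means length in $(\lambda/2,\lambda]$. For an area box it means the bounds on width and height. If no steep item remains, put $E_Z=\emptyset$.

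By (1) and (2), all of $E_Z$ fits in the freed space. Move to $Z$ the items of $E_Z$ that are still in L-packings. Every steep item in a box now lies in some $E_Z$.

*Step 7: labels.* Label a side of a steep item with arm $\alpha$ of a piece if all of the following hold:

- the side matches $\alpha$, and the item's cost lies in the cost interval of that arm of the piece;
- if the other side matches some $\beta$, then $\alpha$ sees $\beta$;
- the item lies in no set $E_{\alpha',u}$ or $E_Z$.

Each side gets at most one label, and all items in pieces are available to their arms.

The rule compares width, height and cost with constantly many numbers, and this count does not depend on the grid. Discard the items in blocks that are divided by one of these comparisons, and leave their cells unlabelled. The rule is now constant on cells. This proves (a).

*Proof of (b).* Consider a piece ending at $u$, and put $s=s_\alpha(u)$. Reserve thickness $16\pi s/\lambda_\alpha$ for its arm $\alpha$. By (2), this suffices for all available items together. The stack from Step 5 obeys the same bound.

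There are constantly many pieces, and $s_\alpha(\cdot)$ is non-decreasing. So all reserves and boxes in the direction of $\alpha$ up to $u$ have total thickness at most a constant times $\pi s/\lambda_\alpha$. This is at most $\delta s/\lambda_\alpha$, for the $\delta$ of Step 1. By (3), the rectangle left at each breakpoint is at least as large as it was originally. Hence all boxes, corners and holes fit.

*Proof of (c).* Let the sides of a shared item match $\alpha$ and $\beta$. These arms are partners, and the item's cost is at most $\min\{s_\alpha,s_\beta\}$.

Suppose that $\gamma$ is a partner of $\beta$ above $\alpha$. One side of the item is at most $\lambda'_\gamma$. By (4), the other is at most $32\pi s_\gamma/\lambda_\gamma$. The item lies outside $E_{\gamma,u}$ for the last breakpoint $u$, so its cost exceeds $s_\gamma$. By symmetry, its cost lies in $I_{\alpha\beta}$.

By Step 3, the item's two labels therefore have the same cost interval, and it is contained in $I_{\alpha\beta}$. So each arm of a piece is linked to at most one arm of a piece. The thicknesses of its shared items lie in a single range, which gives the factor $4/3$.

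Walk through a component, leaving each piece by the arm through which it was not entered. By (4), the values $\lambda$ of the entered arms strictly decrease. Thus a component is a chain with $O(k)$ links.

The items of one link have area in $(\frac12\lambda_\alpha\lambda_\beta,\lambda_\alpha\lambda_\beta]$ and profit in $[\varepsilon/n,1]$. By (5), their costs differ by a factor of at most $(2n/\varepsilon)^{1/b}$. A component therefore has
$$O\!\left(k\varepsilon^{-3}\left(1+\frac{\log(2n/\varepsilon)}{b}\right)\right)$$
types, with an absolute implied constant. A large enough $b$ gives (c). ∎

## 4 Main Algorithm

The algorithm guesses $r$, the tree and node kinds of the layout in Lemma 7, the labelling and the corners. The number of choices depends only on $\varepsilon$. It does not guess the sizes of the rectangles.

### 4.1 Filling the L-nodes

To *resolve* a type is to keep exactly one of the two labelled sides of each of its items.

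**Lemma 8.** *For each type we can list at most $\kappa$ resolutions with the following property. For some choice of one resolution per type, the L-nodes have valid sequences that respect these resolutions and lose $O(\varepsilon)$ profit in total.*

*Proof.* We first create some room. In each arm, divide the shared items into consecutive groups of $1/\varepsilon$. Delete the first group, and the least profitable item of each other full group. By Lemma 7(c), the deletion in one group pays for increasing all thicknesses in the next group by a factor $1+\varepsilon/2$. So each remaining shared item may be replaced by any item of its type that is no longer.

Consider a type with $\nu$ items. Rank them by width (side 1) and by height (side 2). Cut each ranking into intervals of $\lceil\varepsilon\nu\rceil$ ranks. The intersections of these intervals form at most $\varepsilon^{-2}$ *tiles*. Order each tile arbitrarily. A listed resolution chooses in each tile a prefix whose size is a multiple of $\lceil\varepsilon^3\nu\rceil$. It keeps side 1 in the prefix and side 2 elsewhere. There are at most $\kappa$ choices.

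Let $O_\sigma$ be the packed items of the type whose length is side $\sigma$. In each tile $T$, take a prefix containing exactly $|O_1\cap T|$ items of $O_1\cup O_2$, and round its size down to a permitted value. Let $O'_\sigma$ be the items of $O_1\cup O_2$ that keep side $\sigma$.

In each tile, $O'_\sigma$ has at most $\varepsilon^3\nu$ fewer items than $O_\sigma$. An initial segment of ranking $\sigma$ consists of whole tiles and at most $\varepsilon\nu$ further items. So in any such segment the deficit is at most $2\varepsilon\nu$.

Drop the $\lfloor2\varepsilon\nu\rfloor$ items of lowest rank from $O_\sigma$. Replace its $j$-th remaining item by the $j$-th item of $O'_\sigma$, which is no longer. This loses an $O(\varepsilon)$ fraction of the total profit of the type. Lemma 4 bounds the sum over all types. ∎

For each component within the bound of Lemma 7(c), try all combinations of resolutions. Their number is at most a constant times $n$. Each combination gives disjoint item sets to the arms. Apply Theorem 2 to every L-node, with profits in units of $\varepsilon/n$, and keep the best combination for the component. By Lemmas 4 and 8, the total loss is $O(\varepsilon)$.

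### 4.2 Filling the boxes

From now on we no longer require the lengths in a stack to be within a factor 2. We first bound the supply of sparse items.

**Lemma 9.** *We can compute a set of light sparse items whose total profit is at most a constant, such that restricting the light sparse items in boxes to this set loses $O(\varepsilon)$.*

*Proof.* Put $\theta=\varepsilon\delta$. A light sparse item has area at most $\pi/\varepsilon$, so its shorter side is at most $\theta$. Group these items by which side is longer, by that side rounded up to a multiple of $\theta$, and by cost rounded to a power of $1+\varepsilon$. In each group, keep items in increasing order of the longer side until their area reaches 2 or the group is exhausted. A sparse item has profit at most 8 times its area, so the kept items have constant total profit.

From each stack, delete the light sparse items of length below $\delta$. Their area is at most $\delta$.

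If the sparse items of an area box have area below $\delta$, delete them. Otherwise $a',b'\ge\delta$. In that case increase $a,b$ by $\theta$ and decrease $a',b'$ by $\theta$. The capacity falls by at most $2\theta$, and we compensate by deleting sparse items of profit $O(\theta)$.

Now fix a box, a group and an orientation. Suppose that the corresponding packed items that were not kept have area $A$. Replace them by unused kept items of the group, of total area between $(1-\varepsilon)A-\pi/\varepsilon$ and $(1-\varepsilon)A$. Enough such items exist because the packing has area at most 1.

The longer sides do not grow, and the shorter sides are at most $\theta$. So area boxes remain feasible. In a stack, the lengths fall by at most a factor $1-\varepsilon$, so the total thickness does not grow. Each replacement loses an $O(\varepsilon)$ fraction of the replaced profit, plus $O(\pi/\varepsilon)$. ∎

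Let $P$ consist of this set and the unlabelled light dense items. Its total profit is at most a constant. The next lemma is a multidimensional form of linear grouping [7].

**Lemma 10.** *For constant $R$, we can list constantly many tuples $(S'_1,\dots,S'_R)$ of disjoint subsets of $P$ with the following property. For any disjoint $S_1,\dots,S_R\subseteq P$, some listed tuple has total profit at least $\sum_jp(S_j)-O(\varepsilon)$, and no $S'_j$ in it exceeds $S_j$ in maximum width, maximum height, total width, total height or total area.*

*Proof.* Sort $P$ by each of the five functions $w$, $h$, $w/p$, $h/p$ and $wh/p$. Cut each list into constantly many blocks of profit at most $\delta=\varepsilon/R$. Intersecting blocks from the five lists partitions $P$ into a constant number $T$ of parts.

Guess the profit of each $S_j$ in each part, rounded down to a multiple of $\delta/T$. Give $S'_j$ arbitrary unused items of that part, with profit at most the guess and at least the guess minus $\pi$. Then, for each of the five functions $g$, remove from $S'_j$ the items with the largest values of $g$ until profit $\delta$ has been removed or nothing is left. The total loss is $O(\varepsilon)$.

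Fix $g$ and a number $t$. Before the removal, $S'_j$ had no more profit than $S_j$ in any block. At most one block of the list for $g$ has items on both sides of $t$. After the removal, therefore,
$$p(\{i\in S'_j:g(i)>t\})\le p(\{i\in S_j:g(i)>t\}).$$
For $g=w$ and $g=h$ this compares the maxima. For the other three functions, integrating over $t$ compares the sums $\sum_i p(i)g(i)$, which are the three totals. ∎

We apply the lemma with one set per box and orientation. For the right tuple, each box can hold its new items. The algorithm lists the following *shapes* for each box: the horizontal stack, the vertical stack, and the NFDH packings for all strip widths. There are only $O(n^2)$ of these. Indeed, an NFDH packing is unchanged if the strip is narrowed to its widest shelf, and a shelf consists of consecutive items in height order.

### 4.3 Adding heavy items

*Proof of Theorem 1.* By [2], in time $2^{O(m)}n^{O(1)}$ we can construct a family of $m$-colourings of the heavy items such that any set of at most $m$ of them gets distinct colours in some member of the family. Try each colouring. For each heavy leaf, guess a distinct colour and its item's profit, rounded down to a multiple of $\varepsilon/m$. The shapes of the leaf are the heavy items of that colour and at least that profit, in all permitted orientations.

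Different nodes now draw on disjoint item sets. It remains to choose one shape per leaf so that everything fits. As in [18], we compute bottom-up the minimal pairs (width, height) that each subtree can attain.

- A vertical cut combines two pairs into $(w_1+w_2,\max\{h_1,h_2\})$. A minimal pair is determined by its height, which comes from one of the children. So the new list is no longer than the two child lists together. Horizontal cuts are symmetric.
- At an L-node we add its fixed sequence in reverse order. A horizontal item of length $\ell$ and thickness $d$ maps $(w,h)$ to $(\max\{w,\ell\},h+d)$, and vertical items are symmetric. The list does not grow.

Thus every list has length at most a constant times $n^2$. We accept if some pair at the root fits in the knapsack, and we output the best accepted packing.

Every accepted packing is a guillotine packing. For the correct guesses, each leaf has a shape that fits in its rectangle in the layout of Lemma 7. By Lemma 7(b) and induction, every node then has such a pair. So we accept a packing of profit $opt-O(\varepsilon)$.

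Since $r<1/\varepsilon$, all constants are bounded by a computable function of $\varepsilon$. Apart from such factors, every step takes time bounded by a fixed polynomial in $|I|$. Rescaling $\varepsilon$ completes the proof. ∎

## 5 Open Problems

The nested averaging arguments make $f$ enormous. Is a running time of $2^{\mathrm{poly}(1/\varepsilon)}|I|^{O(1)}$ possible? Can the dependence on $n$ be made nearly linear? Is there an EPTAS for many identical knapsacks, when their number is part of the input?

## Appendix A: Layouts of Constant Size

Here we prove Lemma 3. All notation is local to this appendix.

### A.1 Packing with extra height

The first lemma is the rounding argument of Kenyon and Rémila [15], stated for our boxes.

**Lemma 11.** *For each $\gamma\in(0,1)$ there is $\delta>0$ with the following property. If items of height at most $\delta H$ are packed in a $W\times H$ rectangle, then they have a layout in $W\times(1+\gamma)H$ with $O_\gamma(1)$ nodes and no L-nodes.*

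*Proof.* Put $\eta=\gamma/10$. Call an item *wide* if its width exceeds $\eta W$, and *narrow* otherwise.

Pile up the wide items with the widest at the bottom. The pile has height at most $H/\eta$. Slice it into groups of height $\eta H$, the last possibly lower, and widen each group to its largest width. If horizontal slicing is allowed, each widened group fits in the space that the preceding group occupied in the given packing. The first group goes on top. This is a sliced packing of height $(1+\eta)H$, and its free area is at least the area of the narrow items.

Each horizontal line meets a multiset of groups, which we call its *configuration*. There are $c=O_\gamma(1)$ possible configurations. Let $x_C$ be the total height of configuration $C$, and $r_C$ its free width.

For each $C$ with $x_C>0$, make a slab of height $x_C+2\delta H$ with one column for each member of $C$. Assign each wide item to the group that contains its bottom edge in the pile. The items assigned to a group exceed its height by at most $\delta H$. Fill the group's columns greedily. A column is closed only when it holds height above $x_C+\delta H$, so all items fit. Each column splits into $O_\gamma(1)$ stacks by width.

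If $r_C\ge2\eta W$, use the rest of the slab as an area box with
$$a=\eta W,\qquad a'=r_C-\eta W,\qquad b=\delta H,\qquad b'=x_C+\delta H.$$
Fill these boxes greedily with narrow items. A box is closed only when it holds area above $a'x_C$. So the narrow items left over have area at most $2\eta W(1+\eta)H\le4\eta WH$. They fit in one more area box, with $a=a'=W/2$, $b=\delta H$ and $b'=8\eta H$.

For $\delta=\eta/(2c+1)$, the total height is at most $(1+10\eta)H$. ∎

A *staircase* is a left-aligned pile of rectangles whose widths lie in $[\frac34W,W]$ and do not increase upwards.

**Lemma 12.** *There is $\delta=\delta(\varepsilon)>0$ with the following property. Suppose that items of height at most $\delta t$ are packed in a staircase of height $t$. Losing at most an $\varepsilon$ fraction of their profit, we can repack them in the staircase as a pile of blocks. Each block is either a single item wider than $W/2$, or one of $O_\varepsilon(1)$ layouts with $O_\varepsilon(1)$ nodes and no L-nodes.*

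*Proof.* For some $\theta=100^{-j}t$ with $0\le j<1/\varepsilon$, the items with bottom edge at a height in $[\theta/100,\theta)$ carry at most an $\varepsilon$ fraction of the profit. Delete them.

For small $\delta$, the items that start lower lie below height $\theta/50$. Those wider than $W/2$ stay at their heights. The others go in an area box with $a=W/2$, $a'=W/4$, $b=\theta/100$ and $b'=8\theta/100$. We place it between the heights $\theta/50$ and $\theta/4$.

Put $y_i=\theta+i\theta/4$ for $i\ge0$ with $y_i<t$, and $\beta=100^{-1/\varepsilon}/2$. The items that start in $[y_i,y_i+\theta/4)$ lie in a rectangle of height $\theta/4+\delta t$, which is no wider than the staircase below $y_i$. For small $\delta$, Lemma 11 turns them into a block of the same width and of height at most $(1+\beta)\theta/4$.

Pile up these blocks from height $\theta/4$. Block $i$ ends at height at most $\theta/2+i\theta/4+\beta t\le y_i$, so it fits. ∎

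### A.2 Proof of Lemma 3

Fix a cutting tree of the packing, with at most one item per leaf. Let $\delta$ be as in Lemma 12, and put $g=\lceil1/\delta\rceil$.

*Generations.* Generation 0 is the root. Let $v$ be a node of generation $j$, of size $W\times H$. Starting from $v$, move to the child of larger area for as long as that child has size at least $\frac34W\times\frac34H$. Let $u$ be the last node reached. The siblings passed on the way are *strips*. We may assume that they are peeled from $v$ in order, leaving $u$.

The *successors* of $v$ belong to generation $j+1$. They are the children of $u$, if any, and some strips chosen as follows in each of the two directions. If there are at most $2^jg/\varepsilon$ strips, choose them all. Otherwise take the $2^jg/\varepsilon$ thickest, empty the $g$ least profitable of these, and choose the rest of them.

Over all generations, emptying loses at most a $2\varepsilon$ fraction of the profit. Each successor has at most $3/4$ of the area of $v$. Let $X_j$ be the set of items that lie in a node of generation $j$ but in no node of generation $j+1$.

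*Expanding a node.* The horizontal strips of $v$ that are not successors form a staircase of some height $t$. Because of the $g$ emptied strips, all its items have height at most $\delta t$. Apply Lemma 12, and peel each block at the time of the strip that contains its top edge. The block is no wider than that strip, and the level after each strip does not increase. Do the same vertically.

The maximal sequences of single items are thin L-packings. So $v$ becomes a layout, of size bounded in terms of $j$ and $\varepsilon$, with its successors as unprocessed leaves. We lose an $\varepsilon$ fraction of the profit of $X_j$ in $v$.

*Clearing a node.* Suppose instead that $X_j$ is deleted. Any sequence of consecutive empty strips can be replaced by two empty rectangles. So guillotine cuts partition $v$ into boundedly many rectangles, each empty or a successor.

**Claim.** *For each $j$ there is $j'>j$, depending only on $j$ and $\varepsilon$, with the following property. If $X_j,\dots,X_{j'-1}$ are deleted, then each node $Q$ of generation $j$ can be turned into a layout without L-nodes, of size bounded in terms of $j$ and $\varepsilon$, losing an $O(\varepsilon)$ fraction of its profit.*

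*Proof.* Scale the axes so that $Q$ is the unit square. For $d\le j'-j$, clearing $d$ generations partitions $Q$ into at most $K_d$ rectangles, where $K_d$ depends only on $j$, $d$ and $\varepsilon$. Each rectangle is empty or is a node of generation $j+d$, of area at most $(3/4)^d$.

Choose $d_0$ with $(3/4)^{d_0}\le\varepsilon$, and put $\rho=1/(2K_{d_0})$. At depth $d_0$, the rectangles of area at least $\rho$ cover at least half of $Q$. Either one of them is empty, or there are at least $1/(2\varepsilon)$ of them and we empty the least profitable. This gives an empty rectangle $F$ with both sides at least $\rho$.

Put $\mu_r=(3/4)^{d_r/2}$ and $\nu_r=\rho^2/(4K_{d_r})$, choosing $d_0<d_1<\cdots$ so that $\mu_{r+1}\le\delta\nu_r$. For some $r<1/\varepsilon$, the items with a side in $(\mu_{r+1},\mu_r]$ carry at most a $2\varepsilon$ fraction of the profit. Delete them.

Consider a non-empty rectangle $P$ at depth $d_r$. One of its sides, say its height $t$, is at most $\mu_r$. So its items have height at most $\mu_{r+1}$.

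- If $t\ge\nu_r$, all its items have height at most $\delta t$.
- If $t<\nu_r$, move its items of width at most $\rho/2$ to $F$. Any other item of height above $\delta t$ covers more than a $\rho\delta/2$ fraction of $P$. Choose $j'$ so that $(3/4)^{j'-j-d_{1/\varepsilon}}\le\rho\delta/2$. Such an item then lies in no node of generation $j'$, so it has already been deleted.

In both cases Lemma 12 applies to $P$, viewed as a staircase with one step. Its single items form a stack.

The items moved to $F$ have sides at most $\rho/2$ and total area at most $K_{d_r}\nu_r=\rho^2/4$. So they form an area box in $F$. ∎

Put $j_0=0$, and let $j_{r+1}$ be the value $j'$ that the claim gives for $j_r$. The sets $X_j$ are disjoint. So for some $r<1/\varepsilon$, the sets $X_{j_r},\dots,X_{j_{r+1}-1}$ together carry at most an $\varepsilon$ fraction of the profit. Delete them, expand all generations before $j_r$, and apply the claim to generation $j_r$. The resulting layout has $O_\varepsilon(1)$ nodes and loses an $O(\varepsilon)$ fraction of the profit. This proves Lemma 3. ∎
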